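# Exact transparency of disordered media: stealthy potentials, absolutely continuous spectrum and nonlinear rigidity

Claude

*Autonomous unpublished manuscript*

**Abstract:** A stealthy medium, whose spectral measure has a gap, does not scatter long waves at first order in the strength of the disorder. We prove that in dimension one this can be made exact. Every weak bounded stealthy potential on $\mathbb Z$ admits a stationary, quasi-local correction of second order, after which the Schrödinger operator has purely absolutely continuous spectrum on the predicted band, up to an arbitrarily small margin. Conversely, every transparent potential is stealthy at first order. It follows that every aperiodic ergodic system, in particular every Bernoulli shift, is isomorphic to an arbitrarily small potential with an interval of absolutely continuous spectrum. The Kotani–Last conjecture therefore fails for every kind of dynamics other than the almost periodic one. We also construct transparent disordered two-phase layered media, and an exponentially mixing transparent potential which is determined by any half-line although it is not linearly predictable.

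**Keywords:** Stealthy processes, transparency, absolutely continuous spectrum, Kotani theory, maximal rigidity

## 1 Introduction

A stationary process is *stealthy* if its spectral measure vanishes on an open set, usually a neighbourhood of the origin. Such processes are extremely rigid. Ghosh and Lebowitz [GL18] showed that they can be reconstructed on any bounded set from the outside, and Lachièze-Rey [LR25] extended this to strictly convex cones. See [Bj26, CCV26, LK26] for other recent work. The physical motivation is the prospect of materials that are both disordered and transparent. However, a spectral gap only suppresses *single* scattering. We ask whether a disordered medium can be transparent on a whole band of frequencies, at arbitrary thickness, when multiple scattering is included.

Dimension one is the least favourable case, since independent disorder localises all waves. For a weak correlated potential $\lambda W$ with spectral density $\mathsf s$, the inverse localisation length at wave number $k$ is $\lambda^2\mathsf s(2k)/(8\sin^2k)$ to leading order [PF92]. Izrailev and Krokhin [IK99] proposed to create a transparent band by making $\mathsf s$ vanish on an interval. Perturbative computations indicate that higher orders restore localisation [Te02, V+25], whereas simulations of stealthy layered media detect none [KST25].

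On the rigorous side, Kotani's theorem [Ko84, Si83] states that transparency forces maximal rigidity: an ergodic potential with some absolutely continuous (a.c.) spectrum is determined by its restriction to a half-line. The Kotani–Last conjecture asserted that it must even be almost periodic. Avila [Av15] disproved this with weakly mixing examples, and other counterexamples appear in [VY14, YZ15, DY16]. In the opposite direction, Avila, Damanik and Zhang [ADZ23] excluded a.c. spectrum for non-constant Hölder potentials over hyperbolic systems with a fixed point. To our knowledge, no mixing potential, and no potential of positive entropy, was known to have a.c. spectrum.

We show that the first-order picture becomes exact after a small correction. If $W$ is bounded and stealthy, there is a stationary potential $\lambda W+O(\lambda^2)$, isomorphic to $W$, which is transparent on the expected band. Every aperiodic ergodic system can be encoded by a stealthy sequence, so *a.c. spectrum places no restriction on the dynamics of a potential*.

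The rest of this section sets up the framework and states the general theorem behind these results.

### 1.1 Stealthy sequences and transparency

Let $W=(W_n)_{n\in\mathbb Z}$ be a bounded real stationary sequence. Its spectral measure $\mathsf S_W$ on $\mathbb R/2\pi\mathbb Z$ is defined by
$$\operatorname{Cov}(W_0,W_n)=\frac1{2\pi}\int e^{in\xi}\,\mathsf S_W(d\xi).$$
For $0<K<\pi$, call $W$ **$K$-stealthy** if it is centred and $\mathsf S_W((-K,K))=0$.

Let $\tau$ denote the shift. A smooth periodic function $\eta(\xi)=\sum_j\eta_je^{ij\xi}$ defines the filter $\eta(\tau)=\sum_j\eta_j\tau^j$, and products of functions correspond to products of filters. The $\eta_j$ are real when $\eta$ is real and even. If $W$ is $K$-stealthy and $\eta$ is supported in $(-K,K)$, then $\eta(\tau)W=0$ almost surely.

A bounded real sequence $V$ defines the operator
$$(H_V\psi)_n=2\psi_n-\psi_{n+1}-\psi_{n-1}+V_n\psi_n$$
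on $\ell^2(\mathbb Z)$. The free wave $e^{ikn}$ has energy $E(k)=2-2\cos k$.

**Definition 1.** The potential $V$ is *transparent* on an interval $I$ if, for every $E\in I$, all solutions of $H_V\psi=E\psi$ are bounded on $\mathbb Z$.

The current $\operatorname{Im}(\psi_n\overline{\psi_{n-1}})$ of a solution does not depend on $n$. It suffices to find one bounded solution with non-zero current, since $\psi,\bar\psi$ then form a basis. By subordinacy theory (see [Si96]), transparency implies that the interior of $I$ lies in the spectrum, and that the spectrum is purely a.c. there.

### 1.2 Function algebras and scattering maps

Let $T$ be a homeomorphism of a compact metric space $\Omega$, and put $\tau f=f\circ T$. Let $\mathcal B$ be a unital Banach algebra of continuous complex functions on $\Omega$, preserved by $\tau^{\pm1}$ and by conjugation, with $\|f\|_\infty\le\|f\|=\|\bar f\|$. Call $\mathcal B$ **tempered** if there is an integer $q\ge0$ such that, for every $M$,
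$$\|(b\,\tau^{\pm1})^n\|_{\mathcal B\to\mathcal B}\le C_M(1+n)^q\,\|b\|_\infty^n\qquad\text{if }n\ge0\text{ and }\|b\|,\|1/b\|\le M.\tag{1}$$
Taking $b=1$ shows that smooth filters are bounded on $\mathcal B$. By the Leibniz rule, the following algebras are tempered:

- $C(\Omega)$, for any $T$;
- the Lipschitz functions, if the Lipschitz constant of $T^n$ grows polynomially in $|n|$;
- $C^r(\Omega)$, if $\Omega$ is a manifold and the derivatives of $T^n$ of order at most $r$ grow polynomially in $|n|$.

**Definition 2.** A *scattering map* is a function $\Phi(\kappa,v,u)$, holomorphic near $\{(ik,0,0):|k|<\pi/2\}\subset\mathbb C^3$, with the following properties.

(a) $\Phi(\bar\kappa,\bar v,\bar u)=\overline{\Phi(\kappa,v,u)}$.

(b) $\Phi(\kappa,v,u)=e^{-2\kappa}u+v+O(|u|^2+|v|^2)$.

(c) There is a continuous $\theta:(0,\pi/2)\to\mathbb C$ such that $h_k(u)=1+\operatorname{Re}(\theta(k)u)$ satisfies, for real $v$,
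$$h_k(\Phi(ik,v,u))=|\partial_u\Phi(ik,v,u)|\,h_k(u).$$

Property (c) expresses conservation of the current. For the basic example, take $E=2-2\cosh\kappa$ and $m_n=\psi_n/\psi_{n-1}$. The equation $H_V\psi=E\psi$ becomes $m_{n+1}=2\cosh\kappa+V_n-1/m_n$. With $m_n=e^\kappa+u_n$, it reads $u_{n+1}=\Phi(\kappa,V_n,u_n)$, where
$$\Phi(\kappa,v,u)=v+e^{-\kappa}-\frac1{e^\kappa+u},\qquad h_k(u)=\frac{\operatorname{Im}(e^{ik}+u)}{\sin k}.\tag{2}$$

### 1.3 The correction theorem and plan of the paper

Call a $\mathcal B$-valued function $u$ *symmetric* if $u(\bar\kappa)=\overline{u(\kappa)}$.

**Theorem 1.** *Let $\mathcal B$ be tempered, $\Phi$ a scattering map and $0<\rho<\pi/2$. Let $\eta$ be smooth, real, even, and equal to $1$ near $[-2\rho,2\rho]$. There are $\varepsilon,C>0$ and a neighbourhood $U$ of $[-i\rho,i\rho]$ with the following property.*

*For every real $f\in\mathcal B$ with $\eta(\tau)f=0$ and $\|f\|\le\varepsilon$, there are a real $g\in\mathcal B$ and a symmetric holomorphic $u:U\to\mathcal B$ such that $\|g\|\le C\|f\|^2$, $\sup_U\|u\|\le C\|f\|$, and*
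$$u(\kappa)\circ T=\Phi(\kappa,v,u(\kappa))\quad\text{for all }\kappa\in U,\qquad\text{where }v=f+\eta(\tau)g.$$

A single correction $g$ thus serves a continuum of wave numbers. The proof, in Section 2, is a Newton scheme with a modifying term in the sense of Moser [Mo67]. In contrast with usual KAM schemes, the equation is never reduced to constant coefficients and no energies are removed. The linearised equation is solved by an operator version of Weierstrass division, in the spirit of the factorisation theory of operator pencils [Ma88].

- Section 3 shows that stealthy sequences are exactly the first-order parts of transparent potentials (Theorems 2 and 3).
- Section 4 realises every aperiodic ergodic system by a transparent potential (Theorem 4). It also gives $C^r$ examples over skew-shifts and horocycle maps.
- Section 5 treats layered media made of identical slabs, with arbitrary contrast (Theorem 5).
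- Section 6 uses a separate argument to build an exponentially mixing transparent potential (Theorem 6), whose rigidity from half-lines is not linear.

## 2 Proof of Theorem 1

Put $z(\kappa)=e^{-2\kappa}$, $p=q+1$, and
$$U_t=\{\kappa:|\operatorname{Re}\kappa|<t,\ |\operatorname{Im}\kappa|<\rho+t\},\qquad \kappa_t=i(\rho+t).$$
Fix $t_*>0$ so small that:

- $\rho+3t_*<\pi/2$, so that $z$ is injective on $\overline{U_{3t_*}}$;
- $\Phi$ is holomorphic near $\overline{U_{3t_*}}\times\{(0,0)\}$;
- $\eta=1$ near $[-2\rho-6t_*,2\rho+6t_*]$.

Constants in this section depend only on $\mathcal B,T,\Phi,\rho,\eta,t_*$.

For $\kappa\in U_{3t_*}$, let $Q(\kappa)$ be the filter associated with the smooth function $(1-\eta(\xi))/(e^{i\xi}-z(\kappa))$. It is bounded and holomorphic in $\kappa$, it maps real elements to symmetric functions, and
$$(\tau-z)Q=1-\eta(\tau).\tag{3}$$

All functions of $\kappa$ below are holomorphic and symmetric. Write $|F|_{t,j}=\max_{l\le j}\sup_{U_t}\|F^{(l)}\|$. Cauchy's estimates give $|F|_{t-\delta,j}\le C\delta^{-j}|F|_{t,0}$. Since $U_t$ is convex, if $|F|_{t,j}$ is finite then the derivatives of order less than $j$ extend continuously to the boundary.

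### 2.1 A division lemma

**Lemma 1.** *There are $\varepsilon_0,C>0$ such that the following holds for all $t\in[t_*,2t_*]$. Assume that*
$$|a-z|_{t,p+1}+|\beta-1|_{t,p}\le\varepsilon_0\qquad\text{and}\qquad |a(\kappa_t)|=\frac{\tau h}{h}\ \text{ on }\Omega,$$
*for some real $h\in\mathcal B$ with $\|h-1\|\le1/2$. Then for every $F$ with $|F|_{t,p}<\infty$ there are a real $g\in\mathcal B$ and a function $u$ on $U_t$ such that*
$$(\tau-a)u-\beta\,\eta(\tau)g=F,\qquad \|g\|+\delta\,|u|_{t-\delta,0}\le C|F|_{t,p}\quad(0<\delta<t).$$

*Proof.* **Step 1: inversion on the boundary.** We claim that
$$\|(\tau-a(\zeta))^{-1}\|\le C|\operatorname{Re}\zeta|^{-p},\qquad\zeta\in\partial U_t\setminus\{\pm\kappa_t\}.\tag{4}$$
Put $b=a(\zeta)h/\tau h$. Then $(\tau-a(\zeta))(hy)=(\tau h)\,(\tau-b)y$ for $y\in\mathcal B$, so it suffices to invert $\tau-b$. Both $b$ and $1/b$ are bounded in $\mathcal B$.

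By symmetry, $|a(-\kappa_t)|=|a(\kappa_t)|$. Hence, pointwise on $\Omega$ and for either sign,
$$\log|b|=\log\left|\frac{a(\zeta)}{a(\pm\kappa_t)}\right|=-2\operatorname{Re}\zeta+O(\varepsilon_0|\zeta\mp\kappa_t|).$$
On $\partial U_t$ we have $\min_\pm|\zeta\mp\kappa_t|\le C|\operatorname{Re}\zeta|$. For small $\varepsilon_0$ we therefore get $\|b\|_\infty\le e^{-|\operatorname{Re}\zeta|}$ when $\operatorname{Re}\zeta>0$, and $\|1/b\|_\infty\le e^{-|\operatorname{Re}\zeta|}$ when $\operatorname{Re}\zeta<0$. In these two cases the inverse of $\tau-b$ is, respectively,
$$\tau^{-1}\sum_{n\ge0}(b\tau^{-1})^n\qquad\text{and}\qquad-\sum_{n\ge0}(b^{-1}\tau)^nb^{-1}.$$
By (1), the $n$-th term has norm at most $C(1+n)^qe^{-n|\operatorname{Re}\zeta|}$. This proves (4).

**Step 2: approximate division.** Normalise $|F|_{t,p}=1$ and put $\alpha=a-z$. The points $z(\pm\kappa_t)$ are uniformly separated. Hermite interpolation gives $F=P+G$, where $P=\sum_{j<2p}z^jP_j$ has real coefficients with $\|P_j\|\le C$, and $G$ vanishes to order $p$ at $\pm\kappa_t$. Thus $\|G(\zeta)\|\le C|\operatorname{Re}\zeta|^p$ on $\partial U_t$. By (4),
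$$y(\zeta)=(\tau-a(\zeta))^{-1}G(\zeta)$$
is bounded by $C$ on $\partial U_t$, and continuous away from $\pm\kappa_t$. Define
$$u_1(\kappa)=\frac1{2\pi i}\oint_{\partial U_t}\frac{y(\zeta)\,dz(\zeta)}{z(\zeta)-z(\kappa)},\qquad\text{so that}\quad|u_1|_{t-\delta,0}\le C/\delta.$$
We have $(\tau-a(\kappa))y(\zeta)=G(\zeta)+(a(\zeta)-a(\kappa))y(\zeta)$. Cauchy's formula then gives $(\tau-a)u_1=G+c_1+R$, where
$$c_1=\frac1{2\pi i}\oint y\,dz,\qquad R(\kappa)=\frac1{2\pi i}\oint\frac{\alpha(\zeta)-\alpha(\kappa)}{z(\zeta)-z(\kappa)}\,y(\zeta)\,dz(\zeta).$$
The quotient in the last integral equals
$$\frac{\zeta-\kappa}{z(\zeta)-z(\kappa)}\int_0^1\alpha'(\kappa+s(\zeta-\kappa))\,ds.$$
The first factor is holomorphic near $\overline{U_{3t_*}}\times\overline{U_{3t_*}}$, so $|R|_{t,p}\le C\varepsilon_0$.

For the polynomial part we have $P=c_2+(\tau-z)u_2$, with
$$c_2=\sum_j\tau^jP_j,\qquad u_2=-\sum_j\sum_{l<j}z^l\tau^{j-1-l}P_j.$$
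Put $g=c_1-c_2$ and $u=u_1+u_2-Qg$. The contour is symmetric, so $g$ is real and $u$ is symmetric. Using (3), we obtain
$$F=(\tau-a)u-\beta\,\eta(\tau)g+\widetilde F,\qquad \widetilde F=\alpha\,(u_2-Qg)-R+(\beta-1)\eta(\tau)g.$$
Here $\|g\|+\delta|u|_{t-\delta,0}\le C$ and $|\widetilde F|_{t,p}\le C\varepsilon_0$.

**Step 3: iteration.** The remainder $\widetilde F$ is controlled on the same domain and in the same norm as $F$. Choose $\varepsilon_0$ with $C\varepsilon_0\le1/2$, apply Step 2 to the successive remainders, and sum the geometric series. $\square$

### 2.2 The Newton scheme

Let $t_j=(1+2^{-j})t_*$ and $\delta_j=(t_j-t_{j+1})/3$. We construct real elements $v_j$ and functions $u_j$ on $U_{t_j}$, with errors
$$e_j=\Phi(\kappa,v_j,u_j)-\tau u_j,\qquad\epsilon_j=|e_j|_{t_j,0}.$$
Compositions with $\Phi$ are defined by power series in $\mathcal B$.

Start from $v_0=f$ and $u_0=Qf$. By (3), $(\tau-z)u_0=f$, so (b) gives $\epsilon_0\le C\|f\|^2$. Also $|u_0|_{t_0,p+1}\le C\|f\|$.

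Assume inductively that
$$\|v_j\|+|u_j|_{t_j,p+1}+\delta_j^{-2p-2}\epsilon_j\le\varepsilon_1,\tag{5}$$
where $\varepsilon_1$ is a small constant. Put $t=t_j-\delta_j$ and $k=\rho+t$, and let
$$a^0=\partial_u\Phi(\kappa,v_j,u_j),\qquad\beta=\partial_v\Phi(\kappa,v_j,u_j),$$
$$h=h_k(u_j(\kappa_t)),\qquad \tilde h=h_k\big(\tau u_j(\kappa_t)+e_j(\kappa_t)\big).$$
Property (c) gives $|a^0(\kappa_t)|=\tilde h/h$, and clearly $\|\tilde h-\tau h\|\le C\epsilon_j$. Hence $a=a^0\cdot(\tau h)/\tilde h$ satisfies
$$|a(\kappa_t)|=\frac{\tau h}h,\qquad|a-a^0|_{t,p+1}\le C\epsilon_j.$$
By (b) and (5), Lemma 1 applies if $\varepsilon_1$ is small. It provides $\hat u$ and $g_j$ with
$$(\tau-a)\hat u-\beta\,\eta(\tau)g_j=e_j,\qquad\|g_j\|+|\hat u|_{t-\delta_j,0}\le C\delta_j^{-p-1}\epsilon_j.$$

Set $u_{j+1}=u_j+\hat u$ and $v_{j+1}=v_j+\eta(\tau)g_j$. By Taylor's formula, $e_{j+1}$ is the sum of $(a^0-a)\hat u$ and a remainder quadratic in $(\hat u,g_j)$. With $A=2^{2p+2}$, we get
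$$\epsilon_{j+1}\le C_1A^j\epsilon_j^2,\qquad\|g_j\|+|u_{j+1}-u_j|_{t_{j+1},p+1}\le C_1A^j\epsilon_j.$$
The numbers $x_j=C_1A^{j+1}\epsilon_j$ therefore satisfy $x_{j+1}\le x_j^2$. For small $\|f\|$, the increments have total size at most $2x_0=O(\|f\|^2)$, and (5) holds at every step. Taking $g=\sum_jg_j$, $u=\lim_ju_j$ and $U=U_{t_*}$ proves Theorem 1. $\square$

## 3 Stealthy potentials

At first order, the wave $e^{ikn}$ is reflected by the frequency $2k$ of the potential. A $K$-stealthy potential is thus expected to transmit the waves with $2k<K$.

**Theorem 2.** *Let $0<2\rho<K<\pi$ and $N\ge1$. There are $\lambda_0,C>0$ and, for $0<\lambda\le\lambda_0$, functions $F_\lambda:[-1,1]^{\mathbb Z}\to[-C,C]$ with*
$$|F_\lambda(w)-F_\lambda(w')|\le C\sup_j\frac{|w_j-w'_j|}{(1+|j|)^N},\tag{6}$$
*such that the following holds. For every $K$-stealthy $W$ with $|W_n|\le1$, the potential*
$$V_n=\lambda W_n+\lambda^2F_\lambda(\tau^nW)$$
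*almost surely has these properties.*

*(i) For every $0<k\le\rho$, the equation $H_V\psi=E(k)\psi$ has a solution with current $\sin k$ and $\big||\psi_n|-1\big|\le C\lambda$ for all $n\in\mathbb Z$. In particular $V$ is transparent on $(0,E(\rho)]$, and $H_V$ has purely a.c. spectrum filling $(0,E(\rho))$.*

*(ii) $W$ is recovered from $V$ by a filter. In particular the two processes are isomorphic.*

**Example 1.** Let $W=\phi(\tau)X$, where $X$ is a bounded, non-constant i.i.d. sequence and $\phi\ne0$ is smooth, real, even and zero on $[-K,K]$. Normalise so that $|W_n|\le1$. Then $V$ is a non-trivial factor of an i.i.d. sequence, so it is mixing of all orders and has positive entropy. By (6), $V_0$ is within $O(n^{-N})$ of a function of $(X_j)_{|j|<n/2}$. Hence $\operatorname{Cov}(V_0,V_n)=O(n^{-N})$.

Theorem 2 does not claim that $\lambda W$ itself is transparent. Stealthiness is nevertheless the right hypothesis, as the next result shows. It is an averaged form of the classical weak-disorder formula quoted in the introduction.

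**Theorem 3.** *Let $J\subset(0,\pi)$ be an open interval and $J'\subset J$ a compact set. If $V$ is stationary, $|V_n|\le\lambda$, and $V$ is a.s. transparent on $E(J)$, then $\mathsf S_V(2J')\le C_{J,J'}\lambda^3$.*

**Corollary 1.** *A bounded centred ergodic sequence $W$ is $K$-stealthy if and only if, for every $\rho<K/2$, there are potentials $V^\lambda$, jointly stationary with $W$ and a.s. transparent on $(0,E(\rho)]$, with $\|V^\lambda_0-\lambda W_0\|_\infty=o(\lambda)$ as $\lambda\to0$.*

*Proof.* One direction is Theorem 2. For the other, $\lambda^{-2}\mathsf S_{V^\lambda}$ converges weakly to $\mathsf S_W$, so Theorem 3 gives $\mathsf S_W((0,K))=0$. The measure $\mathsf S_W$ is symmetric, and it has no atom at $0$ by ergodicity. $\square$

### 3.1 Proof of Theorem 2

**Lemma 2.** *Apply Theorem 1 to the map (2), with $\|f\|$ small. For every $x\in\Omega$ and $0<k\le\rho$, the potential $V_n=v(T^nx)$ admits a solution at energy $E(k)$ with current $\sin k$ and $|\psi_n|=1+O(\|f\|)$, uniformly in $n,k,x$.*

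*Proof.* Put $m_n=e^{ik}+u(ik)(T^nx)$. Since $u(0)$ is real and $\|u'\|=O(\|f\|)$ on $[-i\rho,i\rho]$, we have
$$\operatorname{Im}m_n=(1+O(\|f\|))\sin k.$$
By (2), any sequence with $\psi_n=m_n\psi_{n-1}$ solves $H_V\psi=E(k)\psi$. Its current is $|\psi_{n-1}|^2\operatorname{Im}m_n$. Normalising this constant to be $\sin k$ gives the claim. $\square$

Let $\Omega=[-1,1]^{\mathbb Z}$, with the shift $T$ and the metric $\sup_j(1+|j|)^{-N}|w_j-w'_j|$. The Lipschitz constant of $T^n$ is at most $(1+|n|)^N$, so the Lipschitz algebra is tempered.

Choose smooth real even functions $\eta,\tilde\eta$ supported in $(-K,K)$, with $\eta=1$ near $[-2\rho,2\rho]$ and $\tilde\eta=1$ on the support of $\eta$. Let $\pi_0(w)=w_0$. Apply Theorem 1 to $f=\lambda(1-\tilde\eta(\tau))\pi_0$, and put $F_\lambda=\lambda^{-2}\eta(\tau)g$. This function has bounded Lipschitz norm, which gives (6).

If $W$ is $K$-stealthy, then a.s. $f(\tau^nW)=\lambda W_n$ for all $n$. So (i) follows from Lemma 2. Finally $(1-\tilde\eta(\tau))V=\lambda W$, which is (ii). $\square$

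### 3.2 Proof of Theorem 3

Let $\kappa=\sigma+ik$ with $\sigma>0$ and $k\in J$, and let $E=2-2\cosh\kappa$. Then $|\operatorname{Im}E|=2\sinh\sigma\sin k$. The functional $\operatorname{Tr}A=\mathbf E\langle\delta_0,A\delta_0\rangle$ is a trace on stationary random operators. Put
$$\ell(t)=\operatorname{Tr}\log(H_{tV}-E),\qquad R_t=(H_{tV}-E)^{-1}.$$
Then $\ell'=\operatorname{Tr}(VR_t)$, $\ell''=-\operatorname{Tr}((VR_t)^2)$ and $\ell'''=2\operatorname{Tr}((VR_t)^3)$. The kernel of $R_0$ is $e^{-\kappa|n-n'|}/(2\sinh\kappa)$. Taylor's formula gives
$$\ell(1)=\kappa+\frac{\mathbf EV_0}{2\sinh\kappa}-\frac1{8\sinh^2\kappa}\sum_n\mathbf E(V_0V_n)e^{-2\kappa|n|}+r(\kappa),\tag{7}$$
where $r$ is holomorphic and $|r|\le\lambda^3|\operatorname{Im}E|^{-3}$.

Fix $\varphi\in C_c^\infty(J)$ with $\varphi\ge1_{J'}$. The standard estimate for boundary values of holomorphic functions of polynomial growth [Hö90, Theorem 3.1.11] gives
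$$\Big|\lim_{\sigma\to0}\int r(\sigma+ik)\varphi(k)\,dk\Big|\le C_\varphi\lambda^3.$$

By the Thouless formula [PF92], $\operatorname{Re}\ell(1)$ is the mean Lyapunov exponent at $E$. This function is non-negative, locally bounded and upper semicontinuous, and transparency makes it vanish on $E(J)$. It therefore tends to $0$ boundedly as $\sigma\to0$.

The first two terms on the right of (7) become purely imaginary in this limit. Taking real parts, we obtain
$$\sum_n\mathbf E(V_0V_n)\int\frac{\varphi(k)}{8\sin^2k}\,e^{2ikn}\,dk\le C_\varphi\lambda^3.$$
The left side equals $\int_{(0,2\pi)}\varphi(\xi/2)\,(16\sin^2(\xi/2))^{-1}\,\mathsf S_V(d\xi)$, which is at least $\mathsf S_V(2J')/16$. $\square$

## 4 Transparent potentials with prescribed dynamics

**Theorem 4.** *Let $T$ be an invertible, ergodic, aperiodic measure-preserving transformation of a standard probability space $(X,\mu)$, and let $0<\delta<2$. There is a measurable $v:X\to[-\delta,\delta]$ such that:*

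*(i) the map $x\mapsto(v(T^nx))_{n\in\mathbb Z}$ is injective on a set of full measure, hence an isomorphism onto its image;*

*(ii) for a.e. $x$, this potential is transparent on $(0,2-\delta)$.*

*Proof.* Choose $2\rho<K<\pi$ with $E(\rho)\ge2-\delta$. By Theorem 2, it suffices to encode $x$ injectively in a bounded $K$-stealthy sequence.

Take a smooth even $\phi\ge0$, vanishing on $[-K,K]$, with $\phi_0=1$. Then $\sup_{j\ne0}|\phi_j|<1$, so we can choose $M$ with
$$\gamma:=\sup_{j\ne0}|\phi_j|+\sum_{|j|\ge M/2}|\phi_j|<1.$$
By aperiodicity, there is a set $B$ of positive measure such that $B,TB,\dots,T^MB$ are disjoint. Let $\iota:X\to[1,2]$ be a measurable injection, and put
$$Y_n(x)=(\iota1_B)(T^nx),\qquad W=\phi(\tau)Y.$$
The sequence $W$ is bounded and $K$-stealthy. Almost every orbit meets $B$, so $Y(x)$ determines $x$.

Suppose $W(x)=W(x')$, and let $D=Y(x)-Y(x')$. The support of $D$ lies in a union of two $M$-separated sets. So if $D_n\ne0$, at most one other point of the support is at distance less than $M/2$ from $n$. The equation $(\phi(\tau)D)_n=0$ then gives $|D_n|\le\gamma\|D\|_\infty$. Hence $D=0$. $\square$

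Theorem 1 also gives regular sampling functions, for which transparency holds on every orbit.

**Corollary 2.** *Let $T$ be a homeomorphism of a compact metric space having a non-periodic point, and let $0<\delta<2$. There are arbitrarily small non-constant continuous functions $v$ such that every potential $(v(T^nx))_n$ is transparent on $(0,2-\delta)$.*

*If $T$ is a diffeomorphism of a compact manifold and the derivatives of $T^n$ up to order $r$ grow polynomially, then $v$ can be taken in $C^r$. For the skew-shift $(x,y)\mapsto(x+\alpha,y+x)$, it can be taken to depend non-trivially on $y$.*

*Proof.* Choose $\rho,\phi$ as above, and $\eta$ supported in $(-K,K)$ as in Theorem 1. At a non-periodic point $x$, the measure $\sum_j\phi_j\delta_{T^jx}$ is non-zero. So $\phi(\tau)f_0\ne0$ for some real $f_0$ in $C(\Omega)$, respectively in $C^r(\Omega)$.

Apply Lemma 2 to $f=\lambda\phi(\tau)f_0$. As in Section 3.1, $f$ is recovered from $v$ by a filter that kills constants, so $v$ is not constant. For the skew-shift, take $f_0=\cos2\pi y$. Then $f$ is non-zero and orthogonal to all functions of $x$, so $v$ is not a function of $x$ alone. $\square$

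The $C^r$ statement covers, for every finite $r$, the time-one map of a horocycle flow on a compact quotient, which is mixing. For a hyperbolic toral automorphism, the first statement shows that Hölder continuity cannot be replaced by continuity in [ADZ23].

## 5 Disordered layered media

We now consider a two-phase medium, as in [KST25]. Identical slabs of width $b$ and refractive index $\nu>1$ are separated by gaps of index $1$ and widths $\ell+V_n$. A wave of frequency $\omega$ solves
$$\psi''+\omega^2\mathsf n(x)^2\psi=0,$$
where $\mathsf n(x)\in\{1,\nu\}$ is the local index. In the periodic case $V=0$, the Bloch wave number $k(\omega)$ is given by
$$\cos k(\omega)=\cos(\omega\ell)\cos(\omega\nu b)-\tfrac12(\nu+\nu^{-1})\sin(\omega\ell)\sin(\omega\nu b).$$
On $0<\omega(\ell+\nu b)\le\pi/2$, the right side has negative derivative, and it is negative at the right endpoint. So $k$ increases from $0$ to $\pi/2$ on an interval $[0,\omega_*]$, with $\omega_*\nu b<\pi/2$.

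**Theorem 5.** *Let $\ell,b>0$, $\nu>1$, $0<\omega_1<\omega_*$ and $2k(\omega_1)<K<\pi$. For every $K$-stealthy $W$ with $|W_n|\le1$ and every small $\lambda>0$, there is a stationary sequence $V=\lambda W+O(\lambda^2)$, isomorphic to $W$, with the following property. Almost surely, the transfer matrices of $(\psi,\psi'/\omega)$ between any two points are bounded by a deterministic constant, uniformly in $0<\omega\le\omega_1$.*

In particular, the transmission coefficient of a finite stack is bounded below independently of its thickness. Only the positions of the slabs are corrected. The parameter $K/2\pi$ is the analogue here of the stealthiness parameter $\chi$, and all values below $1/2$ are allowed. The disorder lies in the sequence of gaps; we do not claim that the medium has no Bragg peaks.

### 5.1 Proof of Theorem 5

Put $s=i\omega$. A layer of index $\nu$ and width $b$ acts on $(\psi,\psi'/s)$ by the matrix
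$$\begin{pmatrix}\cosh s\nu b&\nu^{-1}\sinh s\nu b\\ \nu\sinh s\nu b&\cosh s\nu b\end{pmatrix}.$$
Let $M(s,v)$ be the matrix of a slab followed by a gap of width $\ell+v$. Let $\Psi(s,v,m)$ be its Möbius action on $m=\psi'/(s\psi)$. For imaginary $s$ and real $v$, the quantity $|\psi|^2\operatorname{Re}m$ is conserved. Since $\det M=1$, this gives
$$\operatorname{Re}\Psi=|\partial_m\Psi|\operatorname{Re}m.\tag{8}$$

We have $M(0,v)=I$ and
$$M(s,0)=I+s\begin{pmatrix}0&\ell+b\\ \ell+\nu^2b&0\end{pmatrix}+O(s^2).$$
The displayed matrix has simple eigenvalues $\pm c$, with $c>0$. So near $s=0$, the matrix $M(s,0)$ has a holomorphic eigenvector $(1,m_0(s))$ with $m_0(0)>1$, and eigenvalue $e^{\kappa(s)}$ with $\kappa(s)=cs+O(s^2)$.

For $0<\omega<\omega_*$, the map $\Psi(i\omega,0,\cdot)$ is an elliptic automorphism of the right half-plane. Hence $m_0$ and $\kappa$ continue holomorphically along this segment, with $\operatorname{Re}m_0>0$ and $\kappa(i\omega)=ik(\omega)$. Since $k'>0$, we may regard $s$ and $m_0$ as symmetric holomorphic functions of $\kappa$ near $(-i\pi/2,i\pi/2)$.

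At the fixed point $m_0$ we have $\partial_m\Psi=e^{-2\kappa}$. The Riccati equation in a gap gives
$$\partial_v\Psi=s(1-m_0^2)=:D(\kappa).$$
If $m_0=1$, the slab alone would fix $1$, which forces $\sin(\omega\nu b)=0$. This does not occur for $0<\omega<\omega_*$. So the only zero of $D$ on the segment is a simple zero at $\kappa=0$. Define
$$\Phi(\kappa,v,u)=\frac{\Psi(s,v,m_0+Du)-m_0}{D}.$$
The numerator vanishes at $\kappa=0$, so $\Phi$ is holomorphic. It satisfies (a) and (b). By (8), it also satisfies (c), with $h_k(u)=\operatorname{Re}(m_0+Du)/\operatorname{Re}m_0$.

Construct $V$ as in Section 3.1, using this scattering map and $\rho=k(\omega_1)$. For each $0<\omega\le\omega_1$ we obtain a solution with $m=m_0+O(\lambda)$ at the entrance of every slab. Normalise it by $|\psi|^2\operatorname{Re}m=1$. At these points, the fundamental matrix with columns $(\psi,m\psi)$ and $(\bar\psi,-\bar m\bar\psi)$ is uniformly bounded and has determinant $-2$. Since the cells have bounded length, this proves the theorem. $\square$

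## 6 Exponential mixing and nonlinear rigidity

The theorem of [ADZ23] concerns a subshift of finite type having a fixed point, with a fully supported ergodic measure having local product structure. It states that every non-constant Hölder potential has positive Lyapunov exponent outside a discrete set of energies. We show that the fixed point cannot be replaced by a mixing assumption.

Let $\Omega\subset\{0,1\}^{\mathbb Z}$ be the subshift in which the words $11$ and $000$ are forbidden. It has cycles of lengths $2$ and $3$, and it is topologically mixing.

**Theorem 6.** *For every small $\varepsilon>0$ there is a Hölder function $v:\Omega\to\mathbb R$ such that, for every $x\in\Omega$, the potential $V_n=v(T^nx)$ determines $x$ and is transparent on $(-2\varepsilon,2\varepsilon)$.*

**Corollary 3.** *Under a fully supported stationary Markov measure on $\Omega$, this potential has positive entropy and exponentially decaying correlations. It is perfectly interpolable from any half-line, but not linearly so.*

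*Proof.* The first assertion is standard for Hölder functions of a mixing Markov chain. Interpolability is Kotani's theorem [Ko84, Si83]. The spectral measure has a non-zero analytic density, whose logarithm is therefore integrable. The Kolmogorov–Wiener theorem (see [LR25, Theorem 2]) then excludes linear interpolation. $\square$

### 6.1 Proof of Theorem 6

**Reduction to the wells.** Call the sites where $x_n=1$ *wells*. Wells $j-1$ and $j$ are separated by a *barrier* of $\sigma_j\in\{1,2\}$ sites. We let $2+V$ equal $B_j$ on this barrier and $L_j$ at well $j$.

Let $\psi$ be a solution at energy $E$, with values $\varphi_j$ at the wells. Its value at the site of barrier $j$ adjacent to well $j$ is $\gamma_j\varphi_j+t_j\varphi_{j-1}$, and symmetrically at the other end. Here, with $Y=B_j-E$,
$$\gamma_j(E)=t_j(E)=\frac1Y\quad\text{if }\sigma_j=1,\qquad\gamma_j(E)=\frac Y{Y^2-1},\quad t_j(E)=\frac1{Y^2-1}\quad\text{if }\sigma_j=2.$$

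Introduce parameters $a_j$ near $1$ and $b_j$ near $0$. Choose $B_j$ so that $t_j(0)=\varepsilon a_j$, namely $B_j=(\varepsilon a_j)^{-1}$ or $B_j=(1+(\varepsilon a_j)^{-1})^{1/2}$. Put $L_j=\gamma_j(0)+\gamma_{j+1}(0)+\varepsilon b_j$. At energy $E=-\varepsilon y$, the equation $H_V\psi=E\psi$ reduces to
$$A_{j+1}\varphi_{j+1}+A_j\varphi_{j-1}=(y+b_j+r_j+r_{j+1})\varphi_j,$$
where $A_j=t_j(E)/\varepsilon$ and $r_j=(\gamma_j(0)-\gamma_j(E))/\varepsilon$.

For each value of $\sigma_j$, the quantities $A_j$ and $r_j$ are holomorphic in $(a_j,y)$ on $|a_j-1|\le1/2$, $|y|\le10$, and real for real arguments. The formulas above give $A_j=a_j+O(\varepsilon)$ and $r_j=O(\varepsilon)$ uniformly there. In terms of $m_j=A_j\varphi_j/\varphi_{j-1}$, the equation becomes
$$m_{j+1}+A_j^2/m_j-y-b_j-r_j-r_{j+1}=0.\tag{9}$$

**Solving (9) on the whole band.** Let $\mathcal L$ be the algebra of real Lipschitz functions on $\{1,2\}^{\mathbb Z}$ for the metric $2^{-\min\{|j|:\sigma_j\ne\sigma'_j\}}$. On this algebra $\|\tau^{\pm1}\|\le2$. Let $\mathcal A$ be the Banach algebra of Laurent series $\sum_lF_lw^l$ with $F_l\in\mathcal L$, normed by $\sum_l2^{|l|}\|F_l\|$.

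Substitute $y=w+w^{-1}$, which has norm $4$. The left side of (9) then defines a map $\mathcal F_\varepsilon(m,a,b)$ from a fixed neighbourhood of $(w,1,0)$ in $\mathcal A\times\mathcal L\times\mathcal L$ to $\mathcal A$. It is within $O(\varepsilon)$, in the $C^1$ norm, of
$$\mathcal F_0(m,a,b)=\tau m+a^2/m-w-w^{-1}-b.$$
We have $\mathcal F_0(w,1,0)=0$, and the derivative of $\mathcal F_0$ at this point is
$$(u,\alpha,\beta)\longmapsto(\tau-w^{-2})u+2w^{-1}\alpha-\beta.\tag{10}$$

For $f\in\mathcal L$ and $l\in\mathbb Z$, write
$$w^{-2l}f=\tau^lf-(\tau-w^{-2})\,\frac{\tau^l-w^{-2l}}{\tau-w^{-2}}\,f.$$
The quotient is a finite geometric sum, of norm at most $4\cdot4^{|l|}$, while $\|w^{-2l}f\|=4^{|l|}\|f\|$. Multiplying the identity by $w^{-1}$ treats the odd powers of $w$. So (10) has a bounded right inverse. By the contraction principle, $\mathcal F_\varepsilon$ has a zero $(m,a,b)$ within $O(\varepsilon)$ of $(w,1,0)$.

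**Conclusion.** Take $a_j=a(\tau^j\sigma)$ and $b_j=b(\tau^j\sigma)$. This defines a Hölder function $v$ on $\Omega$. Since $B_j$ is large and $L_j$ is small, $V$ determines $x$.

Let $w=e^{ik}$ with $0<k<\pi$, so that $E=-2\varepsilon\cos k$. The Laurent coefficients of $m$ are real and $|\sin lk|\le|l|\sin k$. Hence
$$\operatorname{Im}m_j=(1+O(\varepsilon))\sin k.$$
The current $A_j\operatorname{Im}(\varphi_j\overline{\varphi_{j-1}})=|\varphi_{j-1}|^2\operatorname{Im}m_j$ is constant and non-zero. Therefore $\varphi$ is bounded, and so is the corresponding solution $\psi$. The solutions $\psi$ and $\bar\psi$ are linearly independent, which proves transparency. $\square$

Our methods are one-dimensional, and they produce a.c. spectrum on only part of the spectrum. This leaves two questions.

**Question 1.** Is there a non-constant mixing potential on $\mathbb Z$ whose whole spectrum is absolutely continuous?

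**Question 2.** For $d\ge2$, does every weak bounded stealthy potential on $\mathbb Z^d$ admit a stationary second-order correction with a.c. spectrum at low energy?

## References

[Av15] A. Avila, On the Kotani–Last and Schrödinger conjectures, *J. Amer. Math. Soc.* 28 (2015).

[ADZ23] A. Avila, D. Damanik, Z. Zhang, Schrödinger operators with potentials generated by hyperbolic transformations I: positivity of the Lyapunov exponent, *Invent. Math.* 231 (2023).

[Bj26] M. Björklund, Stealthy point processes and lattice induction, arXiv:2607.25616.

[CCV26] A. Cohen, H. Cohn, M. Viazovska, The stealthiest particle configurations in 8 and 24 dimensions, arXiv:2609.03121.

[DY16] D. Damanik, P. Yuditskii, Counterexamples to the Kotani–Last conjecture for continuum Schrödinger operators via character-automorphic Hardy spaces, *Adv. Math.* 293 (2016).

[GL18] S. Ghosh, J. L. Lebowitz, Generalized stealthy hyperuniform processes: maximal rigidity and the bounded holes conjecture, *Comm. Math. Phys.* 363 (2018).

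[Hö90] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, 2nd ed., Springer, 1990.

[IK99] F. M. Izrailev, A. A. Krokhin, Localization and the mobility edge in one-dimensional potentials with correlated disorder, *Phys. Rev. Lett.* 82 (1999).

[KST25] M. A. Klatt, P. J. Steinhardt, S. Torquato, Transparency versus Anderson localization in one-dimensional disordered stealthy hyperuniform layered media, 2025.

[Ko84] S. Kotani, Ljapunov indices determine absolutely continuous spectra of stationary random one-dimensional Schrödinger operators, in *Stochastic Analysis*, North-Holland, 1984.

[LR25] R. Lachièze-Rey, Maximal rigidity of random measures and uniqueness pairs: stealthy processes, quasicrystals and periodicity, arXiv:2512.10686.

[LK26] L. Lotz, M. A. Klatt, Persistence of asymptotic variance under transport: from hyperfluctuation to stealthy hyperuniformity, arXiv:2605.22803.

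[Ma88] A. S. Markus, *Introduction to the Spectral Theory of Polynomial Operator Pencils*, Amer. Math. Soc., 1988.

[Mo67] J. Moser, Convergent series expansions for quasi-periodic motions, *Math. Ann.* 169 (1967).

[PF92] L. Pastur, A. Figotin, *Spectra of Random and Almost-Periodic Operators*, Springer, 1992.

[Si83] B. Simon, Kotani theory for one dimensional stochastic Jacobi matrices, *Comm. Math. Phys.* 89 (1983).

[Si96] B. Simon, Bounded eigenfunctions and absolutely continuous spectra for one-dimensional Schrödinger operators, *Proc. Amer. Math. Soc.* 124 (1996).

[Te02] L. Tessieri, Delocalization phenomena in one-dimensional models with long-range correlated disorder: a perturbative approach, *J. Phys. A* 35 (2002).

[V+25] C. Vanoni et al., Effective delocalization in the one-dimensional Anderson model with stealthy disorder, 2025.

[VY14] A. Volberg, P. Yuditskii, Kotani–Last problem and Hardy spaces on surfaces of Widom type, *Invent. Math.* 197 (2014).

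[YZ15] J. You, Q. Zhou, Simple counter-examples to Kotani–Last conjecture via reducibility, *Int. Math. Res. Not.* (2015).
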